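\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\begin{abstract}
The gaps between $N$ random points on the unit circle, multiplied by $N$, are asymptotically exponentially distributed. Elkies and McMullen discovered that the fractional parts of $\sqrt n$ follow a different law, and it is conjectured that $\alpha\sqrt n$ has exponential gaps whenever $\alpha^2$ is irrational. We prove that for almost all $\alpha$ the gap distribution of $\alpha\sqrt n$ converges to the exponential law along a set of $N$ of upper density one. In particular, for almost all $\alpha$ no other limit is possible. Furthermore, every prescribed accuracy is attained, on average over $\alpha$, on a set of $N$ of positive lower logarithmic density. The proof does not evaluate higher correlations. It shows that a deviation from Poissonian behavior would make the point configurations so rigid that their entropy drops under rescaling.
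\end{abstract}

\title{Square roots and exponential gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $(x_n)_{n\ge1}$ be a sequence of real numbers. The points $x_1,\dots,x_N$ cut the circle $\R/\Z$ into $N$ arcs, and we write $\Gamma_N(s)$ for the proportion of these arcs whose length is at most $s/N$. The sequence has \emph{exponential gaps} if
$$
\lim_{N\to\infty}\Gamma_N(s)=1-e^{-s},\qquad s\ge0 .
$$
Independent, uniformly distributed random points have this property almost surely. Like the property of having Poissonian pair correlations, which is known to imply equidistribution \cite{alp}, it tests pseudorandomness at the scale of the mean spacing. The interest in such statistics goes back to the Berry--Tabor conjecture \cite{bt}, which is a statement about gaps.\\

Pair correlations are by now understood for many sequences of polynomial growth. They are Poissonian for $\alpha n^d$, $d\ge2$, for almost all $\alpha$ \cite{rs}, and for $\alpha n^2$ under a Diophantine condition \cite{hille}. Gaps are harder, since they depend on the correlations of all orders. These have been computed for lacunary sequences \cite{rz}, for $\alpha(\log n)^A$ with $A>1$ \cite{lt}, and along subsequences for $\alpha n^2$ with certain very well approximable $\alpha$ \cite{rsz}. For typical $\alpha$ the $k$-point correlations of $\alpha n^d$ are known when $d$ is large in terms of $k$ \cite{lrt}, which determines the gaps only approximately. For quadratic polynomials with random coefficients the first four moments of the local counts are Poissonian \cite{pell}, but the high moments are not \cite{sinai}.\\

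Square roots show that the passage from pair correlations to gaps is not a formality. After removing the squares, $\sqrt n$ has Poissonian pair correlations \cite{emv}. However, Elkies and McMullen \cite{em} proved that its gap distribution is not exponential, and comes from a random lattice; see \cite{rt} for a second proof. For $\alpha\sqrt n$ with $\alpha^2$ irrational the gaps are conjectured to be exponential \cite{em,mark}. Here the pair correlations are Poissonian for almost all $\alpha$ \cite{rut}, and higher correlations are known on scales much larger than the mean spacing \cite{l2}. Convergence along a subsequence for almost all $\alpha$ was announced in the preprint \cite{l1}; to our knowledge that preprint was withdrawn, and nothing from it is used below.\\

Write $\Delta_N(\alpha)=\sup_{s\ge0}|\Gamma_N(s)-1+e^{-s}|$ for the sequence $x_n=\alpha\sqrt n$.

\begin{theorem}\label{th1}
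There is a set $\mathcal N\subset\mathbb N$ of upper density one such that
$$
\lim_{N\to\infty,\ N\in\mathcal N}\Delta_N(\alpha)=0\qquad\text{for almost all }\alpha .
$$
Furthermore, for every compact $I\subset(0,\infty)$ and every $\ve>0$, the set of $N$ with $\int_I\Delta_N(\alpha)\,d\alpha\le\ve$ has positive lower logarithmic density.
\end{theorem}

We deduce this from a theorem on lattice points near parabolas. Let $P(x)=c_0+c_1x+c_2x^2$ have coefficients which are uniformly distributed in $\T^3=(\R/\Z)^3$, and consider the random set
$$
\xi_N(P)=\Big\{\Big(\frac nN,\;N(P(n)-m)\Big):\ n,m\in\Z\Big\}\subset\R^2 .
$$

\begin{theorem}\label{th2}
Let $\mathcal U$ be an open neighborhood, in the weak topology, of the law of the planar Poisson process of intensity one. Then the set of $i\in\mathbb N$ for which the law of $\xi_{3^i}$ belongs to $\mathcal U$ has positive lower density.
\end{theorem}

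These results fall short of the conjecture in two respects. We do not obtain convergence along all $N$, and we cannot treat any individual $\alpha$.\\

The idea behind Theorem \ref{th2} is the following. If $\xi_N$ is far from Poissonian, then the presence of a point biases the distribution of the other points. By averaging over many parabolas we turn this bias into a rule which recovers almost every point from the others. Consequently there are few different configurations, and nearby configurations differ by polynomial displacements. A convexity inequality then shows that the entropy of a large piece of the configuration decreases whenever $N$ is divided by a large constant. This cannot happen at almost all scales, since entropy is non-negative.\\

Point processes which are invariant under shears were studied by Davidson, Papangelou and Kallenberg, and Kallenberg's lattice example \cite{kall} shows that linear shears alone do not force the Poisson law. Comparing expansion and contraction by entropy is familiar from measure rigidity \cite{mt}. Lemma \ref{third} is in the spirit of the Friedgut--Kalai--Naor theorem \cite{fkn}. Lemma \ref{few} combines the subsampling argument of Katz and Trevisan \cite{kt} with the analytic continuation used in population recovery. Lemma \ref{convex} is a form of Lov\'asz's convexity of submodular functions \cite{lov}, and Lemma \ref{poly} uses weak regularity \cite{fk}. Averaging over a random prime in order to detect the vanishing of an integer is a standard device, which also appears in \cite{hille}.

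\section{Preliminaries}

Points of the plane are written $(u,y)$, and $\mu$ is Haar measure on $\T^3$. Let $V$ be the space of real polynomials of degree at most two. For $v\in V$ the translation $T_vP=P+v(\cdot/N)/N$ acts on $\xi_N$ by the shear $(u,y)\mapsto(u,y+v(u))$. The map $P\mapsto P(\cdot+h)$, $h\in\Z$, acts by a horizontal translation. Both maps preserve $\mu$.\\

For a reduced fraction $s=a/b$ we set $\langle s,P\rangle=b^2c_0+abc_1+a^2c_2\in\R/\Z$. Any three of these random variables are independent and uniform. We call
$$
H(s,\theta)=\{P:\langle s,P\rangle=\theta\}
$$
a \emph{plane}. For a function $F$ on $\T^3$, let $F_s$ be the part of its Fourier series whose frequencies $k=(k_0,k_1,k_2)$ are non-zero multiples of $(b^2,ab,a^2)$. Then $F_s$ is a function of $\theta=\langle s,P\rangle$, and $\E F+F_s(\theta)$ is the mean of $F$ on $H(s,\theta)$. As $s$ varies, these frequencies exhaust the points with $k_0\ne0$ on the cone $k_1^2=k_0k_2$.

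\begin{lemma}\label{third}
Let $q$ be a prime. Let $Y:\T^3\to[-2,2]$ have only frequencies with $q\nmid k_0$. Then
$$
\Big|\E Y^3-\sum_s\E Y_s^3\Big|\le C_q\|Y\|_2\Big\|Y-\sum_sY_s\Big\|_2 .
$$
\end{lemma}

\begin{proof}
For $j\ge0$ and $r \bmod q^j$ let $Y_{j,r}$ be the projection of $Y$ onto the group of frequencies with
$$
q^j\mid k_1-rk_0,\qquad q^{2j}\mid k_2-2rk_1+r^2k_0 .
$$
This is a conditional expectation, so $|Y_{j,r}|\le2$. The groups form a tree. Use $k_0$ and the two quotients as coordinates on one of them. Then the frequencies in its $a$-th child are congruent to $k_0(1,a,a^2)$ modulo $q$. A frequency of $Y$ on the cone lies in exactly one group of each generation. A frequency off the cone eventually lies in none, since $q^{2j}$ would divide $k_1^2-k_0k_2$.

Let $Z=Y_{j,r}$ have children $Z_a$, and put
$$
S=\sum_aZ_a,\qquad D=Z-S,\qquad \sigma^2=\sum_{a\ne b}\E Z_a^2Z_b^2 .
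$$
Any three distinct vectors $(1,a,a^2)$ are independent modulo $q$. Hence $\E Z_aZ_bZ_c=0$ unless $a=b=c$, and $\E Z_a^2Z_bZ_c=0$ if $b\ne c$. Moreover $D$ is orthogonal to all powers of each $Z_a$. It follows that
$$
\Big|\E Z^3-\sum_a\E Z_a^3\Big|\le C_q\big(\sigma\|D\|_2+\|D\|_2^2\big).
$$
It also follows that $\E S^4\ge\E(\sum_aZ_a^2)^2$, so by convexity
$$
\E Z^4\ge\E S^4+4\,\E DS^3\ge\sum_a\E Z_a^4+\sigma^2-C_q\sigma\|D\|_2 .
$$
Over the whole tree, $\|D\|_2^2$ sums to $\|Y-\sum Y_s\|_2^2$. By the second inequality $\sigma^2$ sums to $O_q(\|Y\|_2^2)$. Now sum the first inequality and use Cauchy--Schwarz. Finally $\sum_r\E Y_{j,r}^3\to\sum_s\E Y_s^3$, because any finitely many $s$ are eventually separated and the remaining $L^2$ mass is small.
\end{proof}

A \emph{parabola} in $\F_p^2$ is the graph of a polynomial of degree at most two. We write $\cR_c$ for the average over all parabolas $Q$ through the point $c$.

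\begin{lemma}\label{few}
Let $\Lambda\ge1$ and $\ve>0$, and let $p$ be a sufficiently large prime. There is a family of at most $\exp(p/(\log p)^{1/3})$ functions on $\F_p^2$ with the following property. For every set $S\subset\F_p^2$ with $|S|\le\Lambda p$ and all weights $\psi_z\in[0,1]$, the function
$$
g_S(c)=\cR_c\prod_{z\in Q\cap S,\ z\ne c}(1-\psi_z)
$$
is within $\ve$ of some member of the family outside a set of $\ve p$ points.
\end{lemma}

\begin{proof}
A point $z\ne c$ lies on at most a proportion $1/p$ of the parabolas through $c$. So we may round the weights to multiples of $1/\lceil\log p\rceil$. By pairwise independence, every function $F$ of $Q$ satisfies
\begin{equation}\label{bessel}
\sum_c|\cR_cF-\E F|^2\le p\,\E F^2 .
\end{equation}
Under $\cR_c$ we always omit $c$ from counts and products.

Fix a large integer $k$. Put $\lambda=4\Lambda$, $\rho=(\log p)^{-2}$, $\rho'=(\log p)^{-1/2}$ and
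$$
\phi_j(r)=j!\,\rho^{-j}\,\mathbb P\big(\mathrm{Bin}(r,\rho)\ge j\big).
$$
Then $\phi_{j+1}(r)\le r\phi_j(r-1)$, and $\phi_j(r)\asymp_j\min(r,1/\rho)^j$ for $r\ge j$. For fixed $r$, $\phi_j(r)$ tends to $r(r-1)\cdots(r-j+1)$ as $p\to\infty$. Define
$$
A_1=S,\qquad d_j(c)=\cR_c\,\phi_j(|Q\cap A_j|),\qquad A_{j+1}=\{z\in A_j:d_j(z)\le4\lambda^j\}.
$$
The recursion for $\phi_j$ gives $\E\phi_j(|Q\cap A_j|)\le\lambda^j$ for all $j$. Set $A=A_{2k+1}$ and $B=S\setminus A$.

Choose independent random subsets $S^*\subset S$ and $B^*\subset B$ with retention probabilities $\rho$ and $\rho'$. Put
$$
U=1_{|Q\cap A\cap S^*|<k}\prod_{Q\cap A\cap S^*}(1-\psi_z/\rho),\qquad
F_c(\zeta)=\cR_c\Big[\bar U\prod_{Q\cap B}(1-\psi_z+\psi_z\zeta)\Big],
$$
where $\bar U$ is the mean of $U$ over $S^*$. The statistics
$$
j!\,\rho^{-j}\,\cR_c1_{|Q\cap A_j\cap S^*|\ge j}\qquad\text{and}\qquad\cR_c\Big[U\prod_{Q\cap B^*}(1-\psi_z+\psi_z\zeta)\Big]
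$$
have means $d_j(c)$ and $F_c(1-\rho'+\rho'\zeta)$. For $|\zeta|\le1$, one point changes them by at most $(\log p)^{O_k(1)}/p$. By McDiarmid's inequality and a net in $\zeta$, we can fix samples of sizes at most $2\rho\Lambda p$ and $2\rho'\Lambda p$ for which all these statistics are within $p^{-1/3}$ of their means.

We record $S^*$ with its weights and its intersections with the $A_j$. For each $j\le2k$ this determines the set where the first statistic exceeds $3\lambda^j$. That set contains $A_j\setminus A_{j+1}$, and by \eqref{bessel} it has at most $p(\log p)^{O_k(1)}$ elements. So recording a point of $B^*$ with its weight costs $O_k(\log\log p)$ bits. Altogether there are at most $\exp(p/(\log p)^{1/3})$ records.

For two weighted sets with the same record, the functions $F_c$ differ by at most $2p^{-1/3}$ on the disc $|\zeta-1+\rho'|\le\rho'$, and by at most $2\rho^{-k}$ on the unit disc. The harmonic measure of the small disc seen from $0$ is $\rho'/(1-\rho')$. By the two-constants theorem the values $F_c(0)$ differ by at most $2\rho^{-k}p^{-\rho'/3}$, which tends to $0$.

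It remains to compare $F_c(0)$ with $g_S(c)$. Let $r=|Q\cap A|$ and fix a large $r_1$. For $r\le r_1$, Bonferroni's inequality shows that $\bar U$ differs from $\prod_{Q\cap A}(1-\psi_z)$ by at most $\binom rk+o(1)$. For $r>r_1$ the difference is $O_k(\phi_k(r))$. The mean square of this bound over all $Q$ is at most
$$
\sum_{i=0}^k\frac{\lambda^{2k-i}}{i!\,(k-i)!^2}+O_{k,\lambda}(1/r_1)+o(1),
$$
and the sum is at most $(\lambda+\lambda^2)^k/k!$. Choose $k$ and then $r_1$ large, and apply \eqref{bessel}.
\end{proof}

In the next lemma $(\mathsf M,\nu)$ is a probability space carrying a function $u$ which is uniformly distributed in $[-1,1]$.

\begin{lemma}\label{boxes}
Fix an integer $k$ and a finite-dimensional space $\mathcal E\subset L^\infty(\nu)$. Let $f,h$ be polynomials in $y$ of degree at most $k$ with coefficients in $\mathcal E$. Let $K$ be large, $|u_0|\le1$ and $x=u-u_0$. Write $\|\cdot\|_+$ and $\|\cdot\|_-$ for the mean absolute values over the subsets $|y|\le1/K$ and $|y-x^2|\le1/K$ of $\mathsf M\times\R$, and put
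$$
a_+=\|h\|_++K\|f\|_+,\qquad a_-=\|h\|_-+K\|f-2xh\|_- .
$$
If $K^{-1/2}\le r\le K^{-1/4}$, then on $|x|\le r$, $|y|\le r^2$ we have
$$
|h|\le Cr\sqrt{a_+a_-},\qquad |f|\le Cr^2\sqrt{a_+a_-},
$$
where $C$ depends only on $k$ and $\mathcal E$.
\end{lemma}

\begin{proof}
All coefficients below lie in a fixed finite-dimensional space, spanned by $\mathcal E$ times bounded powers of $u$. For a small fixed $\eta$, the $L^1$ norm on $|x|\ge\eta$ dominates the supremum norm on this space, uniformly in $u_0$. From now on we restrict $\|\cdot\|_\pm$ to $|x|\ge\eta$, which only decreases $a_\pm$.

Let $\phi$ be a polynomial with $\|\phi\|_\pm\le b_\pm$. On $|x|\ge\eta$ its $j$-th derivatives at $y=0$ and $y=x^2$ are $O(K^jb_+)$ and $O(K^jb_-)$ in $L^1$. Merge the lists $(K^jb_+)_{j\ge0}$ and $(K^jb_-)_{j\ge0}$ in increasing order. Let $y_i=0$ or $y_i=x^2$ according to the origin of the entry with index $i\ge0$. That entry is at most $K^{i/2}\sqrt{b_+b_-}$, as one sees by comparing it with the next entry of the other list. Up to a constant it bounds the divided difference $\phi[y_0,\dots,y_i]$, first on $|x|\ge\eta$ and hence everywhere. Newton's interpolation formula now gives
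\begin{equation}\label{newton}
|\phi|\ll\sqrt{b_+b_-},\qquad|\partial_y\phi|\ll K^{1/2}\sqrt{b_+b_-}\qquad(|x|\le r,\ |y|\le2r^2).
\end{equation}

By the symmetry $y\mapsto x^2-y$, $f\mapsto2xh-f$ we may assume $a_+\le a_-$, provided that we treat $|y|\le2r^2$. Put $a=\sqrt{a_+a_-}$. Then $|f(0)|\ll a/K$. The polynomial $\tilde f=(f-f(0))/y$ satisfies $\|\tilde f\|_\pm\ll a_\pm$. So \eqref{newton} gives $|\tilde f|\ll a$, and the bound for $f$ follows. Next,
$$
e=xf-2yh=x(f-2xh)-2(y-x^2)h
$$
satisfies $\|e\|_\pm\ll a_\pm/K$, so that $|\partial_ye|\ll K^{-1/2}a$. The bound for $h$ follows from $2h=x\tilde f-(e-e(0))/y$.
\end{proof}

\begin{lemma}\label{convex}
Let $|\cdot|_\pm$ be norms and $|\cdot|_0$ a seminorm on $\R^d$, with $|x|_0\le C_1\sqrt{|x|_+|x|_-}$. For a compactly supported probability measure $\pi$ put
$$
\Phi_\bullet=\frac1{r_0}\sum_{r=r_0}^{2r_0-1}\int\log\pi\{x':|x'-x|_\bullet\le2^{-r}\}\,d\pi(x).
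$$
If $r_0$ is large in terms of the equivalence constant of the two norms, then
$$
\Phi_0\ge\tfrac12(\Phi_++\Phi_-)-C(d,C_1).
$$
\end{lemma}

\begin{proof}
By John's theorem and simultaneous diagonalization we may assume $|x|_\pm\asymp_d\max_i2^{\pm a_i}|x_i|$ with $a\in\Z^d$. Then $|x|_0\ll\max_i|x_i|$. For $b\in\Z^d$ let $\mathsf H(b)$ be the average over $r$ of the entropy of $(\lfloor2^{r+b_i}x_i\rfloor)_i$. Up to bounded errors, $\Phi_\pm=-\mathsf H(\pm a)$ and $\Phi_0\ge-\mathsf H(0)$.

The function $\mathsf H$ is submodular. By telescoping in $r$, the difference $\mathsf H(b+\mathbf1)-\mathsf H(b)$ is independent of $b$ in any bounded set, up to $o(1)$ as $r_0\to\infty$. Let $a'$ be obtained from $a$ by decreasing its maximal entries by one, and let $j=2\max a_i-1$. The maximum and the minimum of $a-j\mathbf1$ and $-a$ are $-a'$ and $a'-j\mathbf1$. Therefore
$$
\mathsf H(a)+\mathsf H(-a)\ge\mathsf H(a')+\mathsf H(-a')-o(1).
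$$
We iterate until $a$ is constant, and obtain $\mathsf H(a)+\mathsf H(-a)\ge2\mathsf H(0)-o(1)$.
\end{proof}

\section{Proof of Theorem \ref{th1}}

We assume Theorem \ref{th2}. Let $M\to\infty$ along any sequence for which $\xi_M$ converges to the Poisson process. Let $\beta$ have a smooth density with compact support in $(0,\infty)$, let $x$ be uniform in $[0,1]$, and put $P^*(m)=\beta(m+x)^2$. The law of $P^*$ is singular with respect to $\mu$. Nevertheless, we claim that $\xi_M(P^*)$ converges to the Poisson process on the half-plane $u>0$.\\

Let $G=\prod_{z\in\xi_M}(1-\psi(z))$, where $0\le\psi\le1$ is smooth with compact support in $u>0$. Fix $\delta$ small and $L$ large. Let $\bar G$ be the average of $G\circ T_v$ over $v=bu+cu^2$ with $|b|\le L$, $|c|\le L^2$. For the Poisson process, the covariance of $G$ and $G\circ T_v$ is bounded by the area of the overlap of the two supports. This vanishes unless $1+|c|\asymp1+|b|$, and then it is $O(1/(1+|b|))$. Hence
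\begin{equation}\label{var}
\limsup_M\|\bar G-\E G\|_{L^2(\mu)}\ll1/L .
\end{equation}

Now let $\tilde P(m)=\beta(m+h+x)^2+y/M$, where $h$ is a uniform integer in $[0,\delta M/L]$ and $y$ is uniform in $[0,\delta]$. For $v$ as above we have $v(-(h+x)/M)=O(\delta)$. Completing the square gives
$$
T_v\tilde P(m)=\beta'(m+h+x')^2+O(\delta/M),
$$
with a constant error term, where $\beta'=\beta+c/M^3$ and $x'=x+O_L(M^{-2})$. The law of $(\beta',x')$ tends to that of $(\beta,x)$ in total variation. By integrating over $x$ we see that $\xi_M(P^*)$ has $O(1)$ points on average in any compact subset of $u>0$. Translating by $O(\delta)$ therefore changes the mean of $G$ by $O(\delta)$, and
\begin{equation}\label{shift}
\E\bar G(\tilde P)=\E G(P^*)+O(\delta)+o(1).
\end{equation}

With $J\asymp\delta M/L$ and $0\le c_1<1$, the density of $\tilde P$ is
$$
\ll\frac M{\delta J}\sum_{\beta\equiv c_2}\ \sum_{0\le j\le J}1\Big[\Big\|c_0-\frac{(c_1+j)^2}{4\beta}\Big\|\le\frac\delta M\Big],
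$$
where the outer sum has $O(1)$ terms. For $j\ne j'$ the difference of the two centers is linear in $c_1$ with slope $\gg1$. So both conditions hold with probability $O(\delta^2/M^2)$, and the $L^2$ norm of the density is $O(\sqrt L/\delta)$. By \eqref{var}, \eqref{shift} and Cauchy--Schwarz,
$$
\limsup_M|\E G(P^*)-\E G|\ll\delta+\frac1{\delta\sqrt L}.
$$
Letting $L\to\infty$ and then $\delta\to0$ proves the claim. Since the density of $\beta$ was arbitrary, the limit process is independent of $\beta$.\\

Take $\beta=\alpha^{-2}$ and $N\sim\tau M^2$ with $\tau>0$ fixed. If $\alpha\sqrt n=m+x+s/N$, then $\xi_M(P^*)$ has the point $u=m/M$, $y=-2\beta us/\tau+o(1)$. The condition $n\le N$ reads $u\le\alpha\sqrt\tau+o(1)$. Thus disjoint intervals of values of $s$ correspond to disjoint triangles whose areas are the lengths of the intervals. Points with $u\le\eta$ have $n\ll\eta^2N$, so they contribute $O(\eta^2)$ on average.

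Let $E_N(s)$ be the measure of the set of $x$ for which $[x,x+s/N]$ contains none of the first $N$ points. The events that $k$ consecutive intervals of length $s/N$ are empty are asymptotically independent, with probability $e^{-s}$ each. By Jensen's inequality,
$$
\limsup_M\int_I|E_N(s)-e^{-s}|^2\,d\alpha\ll1/k
$$
for every $k$. The function $E_N$ is convex with right derivative $\Gamma_N-1$. Consequently $\Delta_N\to0$ locally in measure. Adding $\eta N$ points changes $\Delta_N$ by $O(\eta)$. So for every fixed $\tau$,
\begin{equation}\label{maxN}
\max_{M^2\le N\le\tau M^2}\Delta_N\to0\qquad\text{locally in measure}.
\end{equation}

It follows that for given $I$ and $\ve$ there is a neighborhood $\mathcal U$ with the following property: if $i$ is large and the law of $\xi_{3^i}$ lies in $\mathcal U$, then $\int_I\Delta_N\le\ve$ for $9^i\le N<9^{i+1}$. Theorem \ref{th2} now gives the second assertion. For the first, choose $M_j$ and $\tau_j\to\infty$ such that \eqref{maxN} holds almost everywhere along $j$, and let $\mathcal N$ be the set of integers in $\bigcup_j[M_j^2,\tau_jM_j^2]$. Negative $\alpha$ follow by reflection.

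\section{Proof of Theorem \ref{th2}}

To avoid a long hierarchy of small parameters we work in a countably saturated nonstandard extension. We write $x\approx y$ if $x-y$ is infinitesimal, and ``almost every'' refers to Loeb measure. Constants $c,C$ are standard and positive.

Assume that the theorem fails. Then there is an infinite $N_0=3^{i_0}$ such that for almost every \emph{level} $N=3^i$, $i_0/2\le i\le i_0$, the law of $\xi_N$ is outside $\mathcal U$. We call these levels \emph{active}. At an active level the standard part of the law is not Poissonian.

\subsection{Tests}

For a modulus $R$ let $\xi_{N,R}(P)$ consist of the points $(n/N,N(P(n)-t))$ with $n\in\Z$ and $t\in\frac1R\Z$. Such a point has the \emph{label} $(n\bmod R,\ t\bmod1)$, and $n\bmod R$ is its \emph{column}. A \emph{test} of standard modulus $M$ is a function
$$
G(P)=\prod_{z\in\xi_{N,M}(P)}(1-\psi(z)),
$$
where $\psi$ is a standard $[0,1]$-valued function of position and label, smooth and compactly supported in $u\ne0$. It is a \emph{right} test if $\psi$ is supported in $u>0$. Counts have bounded second moments. Hence the mean of $G$ on $H(0,t)$ is, up to an infinitesimal, its reduced Palm expectation at a point with label $(0,t)$ at the origin.

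\begin{lemma}\label{heavy}
For every test $G$ and standard $\delta>0$ there is a $C$ such that, for every $s=a/b$, the set $\{\theta:|G_s(\theta)|\ge\delta\}$ contains at most $C$ points which are $1/N$-separated. It is empty if $b>C$.
\end{lemma}

\begin{proof}
On any plane the mean number of points in a standard box is bounded. Thus a translation by $(h/N,y)$ with $M\mid h$ changes the mean of $G$ by $O(|h|/N+|y|)$. If $|G_s(\theta)|\ge\delta$, then $|G_{s+h}|\ge\delta/2$ within distance $cb^2/N$ of $\theta$, for all such $h$ with $|h|\le cN$. The lemma follows from $\sum_h\|G_{s+h}\|_2^2\le1$.
\end{proof}

\begin{lemma}\label{tests}
There are a finite list of right tests with a common modulus $M$, and standard $\kappa,\delta_0,\ve_1>0$, such that the following hold at every active level.
\begin{itemize}
\item[(a)] Some test $G$ of modulus one in the list has $|G_0(0)|\ge\kappa$.
\item[(b)] For some test $G^*$ in the list, $g(y)=G^*_0(y/N)$ satisfies $|g'|\ge\kappa$ on $[-3\ve_1,3\ve_1]$.
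\item[(c)] If the means of all the tests on a plane are within $4\delta_0$ of their means on $H(0,0)$, then the plane is $H(n,y/N)$ with $M\mid n$ and $|n/N|,|y|\le\ve_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $G_0(0)\approx0$ for all right tests of modulus one. Telescoping from right to left shows that, for the standard part of the process, $f(a)=\E\prod_{u>a}(1-\psi)$ satisfies
$$
f(a)=1-\int_{u>a}\psi(u,y)f(u)\,du\,dy .
$$
So the process is Poissonian; this is Watanabe's characterization. This proves (a) at each active level. The function $G_0(y/N)$ has a bounded second derivative, and by Lemma \ref{heavy} it is not nearly constant for finite $y$. So a vertical translate of $G$ satisfies (b). By saturation finitely many tests suffice for all active levels. Let $C_0$ be the constant of Lemma \ref{heavy} for the tests in (a) and $\delta=\kappa/2$.

Let $\mathcal T$ be the class of right tests which depend on $n$ only through its residue modulo one standard prime $q'>C_0$. We claim that a plane $H(a/b,\theta)$ on which all these tests have the same means as on $H(0,0)$, up to infinitesimals, satisfies
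\begin{equation}\label{claim}
b=1,\qquad a/N\approx0,\qquad N\|\theta\|\approx0 .
\end{equation}
Apply the hypothesis to $G(P+jx/q')$, to $G(P+\gamma x/N^2)$ for finite $\gamma$, and to $G(jP)$ for standard $j$. We find that $|G_s|\ge\kappa/2$ at all the points
$$
\theta+jab/q',\qquad\theta+\gamma ab/N^2,\qquad j\theta .
$$
By Lemma \ref{heavy}, $b\le C_0$, every standard prime $q'>C_0$ divides $a$, $a/N\approx0$, and $N\|\theta-\theta_1\|\approx0$ for a standard rational $\theta_1$. The plane is invariant under $P\mapsto P+1/b^2$, and if $b=1$ we may translate it by $a$. Since $\mathcal T$ is invariant under rational shifts of $t$, the failure of \eqref{claim} would give a standard $k\ge2$ with
\begin{equation}\label{period}
F_0(t+1/k)\approx F_0(t)
\end{equation}
for all $F\in\mathcal T$ and all standard rational $t$. We show in two steps that this is impossible.

First, \eqref{period} extends to all tests $F$ which do not depend on $n$, whether or not they are right tests. Let $F$ have modulus $M'$ with $k\mid M'$. For a large prime $q'$ consider the standard part of $\xi_{N,M'q'}$. Let $f$ be a function of position and label, supported in the unit square, bounded by one, and with mean zero under $t\mapsto t+j/k$. By \eqref{period}, the partial products of $1+\gamma f(z)$ from right to left form a non-negative local martingale when $|\gamma|\le1$. So for each $c>0$ there is a $c'>0$ with
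\begin{equation}\label{ld}
\mathbb P\Big(\Big|\sum_zf(z)\Big|\ge cq',\text{ and the square has at most }2M'q'\text{ points}\Big)\le2e^{-c'q'} .
\end{equation}

Now center $F$ at a labeled position $z$ and average it over all parabolas modulo $q'$ through the label of $z$. Subtract the mean under $t\mapsto t+j/k$, and call the resulting random function $f^*(z)$. Then, summing over the points in the unit square,
$$
\E\sum_zf^*(z)\approx M'q'\Big(F_0(0)-\frac1k\sum_jF_0(j/k)\Big).
$$
Round the centers to a fine grid, and discard the few points which share their label modulo $q'$. By Lemma \ref{few}, with probability tending to one, $\sum f^*(z)$ is within $\ve q'$ of $\sum f(z)$ for one of $e^{o(q')}$ deterministic functions $f$ as above. By \eqref{ld} the bracket is infinitesimal. Applying this to shifts of $F$ gives \eqref{period}.

Second, let $\bar\psi$ be the mean of $\psi$ under $t\mapsto t+j/k$. Differentiate $\E\prod(1-\psi)$ along the segment from $\psi$ to $\bar\psi$. The derivative is the integral of $\psi-\bar\psi$ against a Palm expectation, so it vanishes by the first step. Hence independent uniform shifts of the labels by $\frac1k\Z$ preserve the law of the process, and thus its Palm laws. So $F_0(t)\approx\bar F_0(t)$, where $\bar F$ is the test defined by $\bar\psi$. But $\bar F(P)=\tilde F(kP)$ for another test $\tilde F$, and $\bar F_0(t)=\tilde F_0(kt)$. Therefore \eqref{period} holds with $k^2$ in place of $k$, and then with every standard power of $k$. This contradicts (a) and Lemma \ref{heavy}.

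This proves \eqref{claim}. By saturation, finitely many tests of some modulus $M$ give (c), except for the condition $M\mid n$. We add their compositions with $P\mapsto P+x/M$. This map fixes $H(0,0)$ and sends $H(n,\theta)$ to $H(n,\theta+n/M)$, which forces $M\mid n$.
\end{proof}

After multiplying all levels by a fixed power of $3$ and rescaling the tests, we may assume that they are supported in $[\eta,1]\times[-Y_0,Y_0]$. By (b), decreasing $\delta_0$ allows us to keep $\ve_1\le1/10$. We also take $\delta_0\le\kappa/20$.

\subsection{Recognizing points}

Let $\omega=\log\log\log N_0$, and let $p$ be a random prime between $\omega\log N_0$ and $2\omega\log N_0$. Let $q$ be an infinite prime, so small that all constants and thresholds below which depend only on $q$ are at most $\omega^{1/10}$. Put $R=Mqp$.

Let $\bar A_pF(P)$ be the average of $F(P+Q/p)$ over all polynomials $Q$ of degree at most two modulo $p$. Let $A_{p,r}$ be the same average with the condition $Q(r)=0$. The functions $(A_{p,r}-\bar A_p)F$, $r\in\F_p$, are orthogonal on each coset. Their frequencies are non-zero multiples of $(1,r,r^2)$ modulo $p$.

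A non-zero integer of size $N^{O(1)}$ is divisible by $p$ with probability $O(1/\omega)$. Let $F$ be independent of $p$, with Lipschitz constant $N^{O(1)}$ and bounded mean square on the set under consideration. Then Parseval's identity shows that, in mean square over $p$ and $P$,
\begin{equation}\label{prime}
\bar A_pF=\E F+O(\omega^{-1/2})\ \text{ on }\T^3,\qquad A_{p,s}F=\E F+F_s+O(\omega^{-1/2})\ \text{ on }H(s,\theta),
\end{equation}
for all $s$ of height $N^{O(1)}$. The event that $p$ divides the denominator of $s$ is absorbed in the error.

The \emph{signature} of $P$ is the vector of the values $A_{p,0}F(P)$, where $F$ runs through $\bar A_qG$ and the images of the listed tests under $A_{q,0}$. Its \emph{reference value} is its mean on $H(0,0)$. The signature is a function of $\xi_{N,R}(P)$. We define it at any labeled position by translating that position to the origin with label $(0,0)$.

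\begin{lemma}\label{recog}
For almost all $(p,P)$ the following holds at every finite labeled position in column $0$. If the signature is within $\delta_0$ of the reference value, then there is a point of $\xi_{N,R}(P)$ with the same label within distance $2\ve_1$ in each coordinate.
\end{lemma}

\begin{proof}
On a standard box, uniformly in $t$, the signature is Lipschitz in the position with constant
$$
\ll\frac{\#\{\text{points}\}}{pq}+\frac{\#\{q\mid n\}}p+\frac{\#\{p\mid n\}}q+\#\{pq\mid n\},
$$
where the counts refer to a larger box. This is almost surely finite. So a violation persists, with slightly weaker constants, on a set of positions of positive measure. By Fubini's theorem and translation invariance it suffices to treat the origin, in a column which is $0$ modulo $Mq$ and a random $r$ modulo $p$.

Let $\mathcal B_r$ be the set of $P$ for which all $A_{p,r}F$ are within $2\delta_0$ of the reference value, but there is no $n$ in this column with $|n/N|,N\|P(n)\|\le\ve_1$. We must show that almost surely $P-t\notin\mathcal B_r$ for all $t\in\frac1R\Z$.

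Put $D=(A_{q,0}-\bar A_q)G$. By translation, the $q$ orthogonal functions $(A_{q,j}-\bar A_q)G$ have the same norm up to $O(q/N)$. Hence $\E D^2\ll1/q$. Let a bar denote the mean under $P\mapsto P+j/q$, and set
$$
\Theta=\frac{D^2}{1+\sqrt q\,\overline{D^2}},\qquad\chi=\min\big(1,\sqrt q\,\overline{D^2}\big),\qquad Z=\Theta-\bar\Theta,\qquad Y^r=(A_{p,r}-\bar A_p)Z .
$$
Then
$$
D^2\le\Theta+\chi,\qquad \bar\Theta\le q^{-1/2},\qquad \E\chi\ll q^{-1/2},\qquad \E Z^2\ll1/q .
$$

By Lemma \ref{heavy} the reference value of $\bar A_qG$ is $\approx\E G$. So on $\mathcal B_r$ we have $|A_{p,r}D|\ge\kappa/2$, and hence $A_{p,r}(\Theta+\chi)\ge\kappa^2/4$. The function $\chi$ is invariant under shifts by $1/q$. By orthogonality, the probability that $A_{p,r}\chi(P-t)\ge\kappa^2/10$ for some $t$ is $O(q^{-1/2})$. By \eqref{prime}, almost surely $\bar A_pZ(P-t)\approx0$ for all $t$. Since there are $R=Mqp$ values of $t$, it remains to prove that, on average over $p$,
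\begin{equation}\label{goal}
q\sum_r\mu\big(\mathcal B_r\cap\{Y^r\ge\kappa^2/10\}\big)\approx0 .
\end{equation}

In the rest of the proof all estimates are averaged over $p$, and $e$ denotes quantities of size $O_q(\omega^{-1/2})$. The frequencies of $Y^r$ satisfy $q\nmid k_0$ and $p\mid k_1^2-k_0k_2$. So the total squared mass of the $Y^r$ off the cone is $O(1/\omega)$. Up to the same error, their components on the cone are the $Z_s$ with $s\equiv r$. Lemma \ref{third} gives
$$
\sum_r\E(Y^r)^3=\sum_s\E Z_s^3+e .
$$
We may discard the $s$ of height greater than $N^{C}$. Let $E_s=\{|Z_s|>q^{-1/2}\}$. These sets are unions of planes, they are pairwise independent, and $\sum_s\mu(E_s)\ll1$. The overlaps of those with congruent indices modulo $p$ have total measure $O(1/\omega)$. By \eqref{prime}, $Y^r$ agrees with $Z_s$ on $E_s$, $s\equiv r$, up to a total $L^1$ error $e$. For the term $\bar A_pZ$ we use here that $\sum_s1_{E_s}$ is bounded in $L^2$. With $E^r=\bigcup_{s\equiv r}E_s$ we obtain
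$$
\sum_r\int_{\T^3\setminus E^r}(Y^r)^3\le q^{-1/2}\,\E Z^2+e .
$$
On the other hand $Y^r\ge-q^{-1/2}-|\bar A_pZ|$. By orthogonality on each coset, the negative parts of these cubes contribute at most $q^{-1/2}\E Z^2+e$. Thus the part of the left-hand side of \eqref{goal} outside the sets $E^r$ is $O(q^{-1/2})+e\approx0$.

Finally let $P\in E_s\cap\mathcal B_r$ with $s=a/b\equiv r$. By \eqref{prime}, outside a total measure $O(1/\omega)$ the mean of each $F$ on the plane $H(s,\theta)\ni P$ is within $3\delta_0$ of the reference value. If $q\nmid a$, the mean of $A_{q,0}G$ on this plane is $\E G+\frac1q\sum_jG_s(\theta+j/q)\approx\E G$, a contradiction. So $q\mid a$, and the operator $A_{q,0}$ does not change means on this plane. Now Lemma \ref{tests}(c) contradicts $P\in\mathcal B_r$.
\end{proof}

\subsection{Matching configurations}

From now on the points of $P$ are those of $\xi_{N,R}(P)$. At positions with $u>0$ we use the mirror images of the tests. Then signatures at positions with $|u|\le1$ involve only points with $|u|\le1$. The following properties hold almost surely in every standard box.
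\begin{itemize}
\item[(R1)] For each label modulo $Mq$, the points with this label are equidistributed with the expected density. Almost every point is the only one with its label modulo $p$.
\item[(R2)] For almost every point $\ell$, the configurations of modulus $M$ on the parabolas modulo $pq$ through $\ell$, seen from $\ell$, are empirically distributed according to the Palm law, and have the correct mean counts.
\item[(R3)] Almost every column satisfies the conclusion of Lemma \ref{recog}.
\end{itemize}
Indeed (R1) follows from second moments, and (R2) from \eqref{prime}. By saturation these properties hold on an internal set of probability $\approx1$, with exceptional proportions bounded by one infinitesimal $\sigma$. We may also require that the mean square number of points per column is at most $\sigma^{-1/2}$. Then any $\sigma R$ columns contain a negligible part of the points. We call such $P$ \emph{regular}.\\

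Let $L$ be infinite. Put
$$
\cD_L=[-1,1]\times[-L,L],\qquad\rho_L\big((u,y),(u',y')\big)=L|u-u'|+|y-y'| .
$$
The \emph{pencil} of $v\in V$ consists of the points with $|u|\le2$ and $|y-v(u)|\le Y_0+2$. An \emph{incidence} is a pair $(\ell,v)$ with $|u_\ell|\le1$, $|y_\ell-v(u_\ell)|\le1$ and $v/L$ finite. Incidences are measured by Lebesgue measure in $v/L$ times $1/R$ times counting measure. We call $P$ \emph{good at scale $L$} if the following hold for every standard $C$.
\begin{itemize}
\item[(G1)] The $v$ with $|v|\le CL$ for which $T_{-v}P$ is irregular are negligible, even with the weight $(1+\#\mathrm{pencil}(v)/R)^2$.
\item[(G2)] The points $(u,y/L)$ are equidistributed with density $RL$.
\item[(G3)] The sum of $\min(1,1/\rho_L)$ over pairs of distinct points with $|u|\le C$, $|y|\le CL$ and equal labels modulo $p$ is infinitesimal relative to $RL$.
\end{itemize}
This notion is unchanged if $L$ is multiplied by a standard factor, or if $P$ is sheared by some $v=O(L)$.

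Put $l_0=\log N_0/(\log\log N_0)^{1/4}$. For almost every $p$ there is an internal set $\cG$ with $\mu(\cG)\approx1$ whose elements are good at all infinite scales $L\le e^{3l_0}$. For (G1) this follows from the maximal ergodic inequality for $V$. For (G2) the relative variances $O(1/RL)$ are summable over dyadic $L$. For (G3) the relative mean is $O(R/p^2)$ at each of the $O(l_0)$ dyadic scales, and $l_0R/p^2\approx0$.\\

For a labeled position $z$ let $\Phi_P(z)=\max(0,1-\rho)$, where $\rho$ is the $\rho_L$-distance from $z$ to the nearest point of $P$ with the same label. Define a pseudometric on $\T^3$ by
$$
d_L(P,P')=\frac1R\sum_{\text{labels}}\int_{\cD_L}|\Phi_P-\Phi_{P'}| .
$$
Call two points \emph{partners} if they have the same label and distance less than one. For good $P,P'$, almost every point has at most one partner, by (G3). Up to infinitesimals, $d_L$ is then comparable to the mean over the points in $\cD_L$ of the distance to the partner, counted as one if there is none. We ignore infinitesimals in estimates for $d_L$.

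Let $\ell=(u,y)$ with $|u|\le1$ and $|y|\le(1+\eta/30)L$. Let $V_\ell$ consist of the polynomials $a+b(x-u)+\gamma(x-u)^2$ with
$$
|a-y|\le1,\qquad L/10\le|b|\le L/5,\qquad|\gamma|\le L/20 .
$$
The sign of $b$ is chosen so that the graph moves towards $y=0$ on the side where the tests are supported. For $v\in V_\ell$, the signature at $\ell$ after shearing by $-v$ involves only points of $\cD_L$. Each of them is involved for a proportion $O(1/L)$ of $V_\ell$.

\begin{lemma}\label{match}
Let $P,P'$ be good at scale $L$.
\begin{itemize}
\item[(a)] For almost every incidence $(\ell,v)$ of $P$, every point of $P'$ in the pencil of $v$ with the same label modulo $p$ as $\ell$ is at finite distance from $\ell$.
\item[(b)] Let $\delta\le\delta_0$ be standard. For almost every point $\ell$ of $P$ the following holds. If the signature of $T_{-v}P'$ at the sheared position of $\ell$ is within $\delta$ of the reference value for half of the $v\in V_\ell$, then $P'$ has a point with the label of $\ell$ within distance $C\delta$.
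\item[(c)] There is a standard $\ve_0>0$ such that, if $d_L(P,P')\le\ve_0$, then almost every point of $P$ in $\cD_{(1+\eta/30)L}$ has a partner within distance $Cd_L(P,P')$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Two points with $L|u-u'|\asymp2^j$ in a common pencil have distance $O(2^j)$. They share a pencil for a proportion $O(2^{-j}/L)$ of the $v$. Cut the plane into cells of $\rho_L$-size $2^j$, and use $2ab\le a^2+b^2$ for each cell and each label modulo $p$. This bounds the number of such pairs by $O(RL)$ plus a multiple of the number of pairs of distinct points at distance $O(2^j)$ within $P$ or within $P'$. By (G3), all $j\ge j_0$ together contribute $O(2^{-j_0})$ to the measure of incidences.

(b) By (G1) and (R3), for almost all these $v$ there is a point $\ell'$ of $P'$ with the right label within $2\ve_1$ of $\ell$ after shearing. By (a) and (G3), $\ell'$ is at finite distance from $\ell$ and does not depend on $v$. Its vertical offset after shearing is $w\approx y'-y-b(u'-u)$. By (R2), the $G^*$-component of the signature differs from its reference value by $g(w)-g(0)$. So $|w|\le\delta/\kappa$ for half of the $v$. Since $w$ is affine in $b$, the assertion follows.

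(c) A point which shares no column with $\ell$ modulo $p$ or $q$ lies on a proportion $1/pq$ of the relevant parabolas. The remaining points contribute an infinitesimal amount for almost every incidence, by (R1) and (a). So the signatures for $P$ and $P'$ differ by at most $C/R$ times the sum of the partner distances of the points involved. The average of this over $V_\ell$ is $O(d_L)$. The signature for $P$ has the reference value by (R2). Now apply Markov's inequality and (b).
\end{proof}

By iterating (c) we see that, for standard $K\ge2$ and $d_L(P,P')\le K^{-C}$,
\begin{equation}\label{extend}
\text{almost every point in }\cD_{KL}\text{ has a partner within }\rho_{KL}\text{-distance }K^Cd_L(P,P').
\end{equation}

Next we linearize. Let $P',P''$ be good and within a small distance $\ve$ of $P$. For a point $\ell$ of $P$ with partners $(u',y')$ and $(u'',y'')$ put
$$
X(\ell)=(X_u,X_y)=\big(L(u''-u'),\,y''-y'\big),\qquad w(\ell,v)=X_y(\ell)-\frac{v'(u_\ell)}LX_u(\ell).
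$$
Thus $w$ is the vertical displacement after shearing, while the horizontal displacement is infinitesimal. Let $\mathsf k(\ell,m,v)$ be $R/g'(0)$ times the derivative with respect to $y_m$ of the $G^*$-component of the signature of $T_{-v}P$ at $\ell$. We set it to zero if $m$ shares a column with $\ell$ modulo $p$ or $q$. Then $\mathsf k$ is bounded, and $R^{-1}\sum_m\mathsf k\approx1$ for almost every incidence, by (R2). Define
$$
\cL X(\ell,v)=w(\ell,v)-\frac1R\sum_m\mathsf k(\ell,m,v)\,w(m,v).
$$

The signatures at both partners have the reference value. We subtract them and apply Taylor's formula. The second-order terms are controlled by (R2), since counts have finite second moments under the Palm law. This gives
\begin{equation}\label{lin}
|\cL X|\le C\ve\|X\|_\infty
\end{equation}
for almost every incidence whose tests stay in $\cD_L$. Now average the definition of $\cL$ over the two halves of $V_\ell$ with small and with large $|b|$, and solve for $X(\ell)$. We obtain
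\begin{equation}\label{fred}
X=\mathcal KX+\mathcal B\cL X ,
\end{equation}
where $\mathcal B$ is bounded on $L^2$ and $L^\infty$. The operator $\mathcal K$ has a bounded kernel with respect to normalized counting measure on $\cD_L$, and hence bounded Hilbert--Schmidt norm. The same statements hold on $\cD_{KL}$, with constants depending on $K$.

\begin{lemma}\label{cover}
After decreasing $\ve_0$, the following hold.
\begin{itemize}
\item[(a)] For standard $\ve\le2\ve_0$, every set of $d_L$-diameter at most $\ve$ whose elements are good at scale $L$ is a union of $C$ sets of $d_L$-diameter and $d_{3L}$-diameter at most $\ve/2$. The constant $C$ does not depend on $\ve$ or $L$.
\item[(b)] $\cG$ is a union of $e^{l_0}$ sets of infinitesimal $d_q$-diameter.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Measure displacements from one element of the set. They satisfy $\|X\|_\infty\le C\ve$ and $X=\mathcal KX+O(\ve^2)$. So they lie in boundedly many sets of $L^2$-diameter $c\ve$, where $c$ is a small constant. Now use \eqref{extend}.

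(b) Take $L=q$, and place positions and shears on a grid of mesh $1/q$. Fix a grid point, a label modulo $Mq$, a test, and a parabola modulo $q$. The remaining average in the signature is then a function $g_S$ as in Lemma \ref{few}, after discarding the points which share a label modulo $p$. Apply that lemma with $\Lambda=q^2$ and $\ve=q^{-20}$ whenever $|S|\le\Lambda p$, and record the approximating functions. The logarithm of the number of records is at most $q^{O(1)}p/(\log p)^{1/3}\le l_0$.

Let $P,P'\in\cG$ have the same record. By (R1), (G1) and Lemma \ref{match}(a), rounding, discarding and the exceptional labels have an infinitesimal effect at almost every incidence of $P$. So the two signatures agree there, and Lemma \ref{match}(b) applies with every standard $\delta$.
\end{proof}

\subsection{Displacements are polynomial}

From now on $L=2^l$, where $l$ is a random integer in $[l_0,2l_0]$.

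\begin{lemma}\label{poly}
For almost all $(l,p,P)$ there are a probability space $(\mathsf M,\nu)$, a measurable mark $\mathsf m(\ell)\in\mathsf M$ which includes $u_\ell\in[-1,1]$, an integer $k$ and a finite-dimensional space $\mathcal E\subset L^\infty(\nu)$ with the following properties. The pairs $(\mathsf m(\ell),y_\ell/L)$ are distributed according to $\nu$ times Lebesgue measure. For every standard $K$, each $L^2$ solution of $\cL X=0$ on $\cD_{KL}$ is a polynomial in $y/L$ of degree at most $k$ with coefficients in $\mathcal E$.
\end{lemma}

\begin{proof}
We begin with a smoothing property. Let $f$ be a bounded function of the points, and let $\tilde f(u,y/L)$ be its conditional expectation given the standard part of $(u,y/L)$. Then for almost every $v$,
\begin{equation}\label{smooth}
\frac1R\sum_{m\in\mathrm{pencil}(v)}f(m)\approx(2Y_0+4)\int\tilde f\big(u,v(u)/L\big)\,du .
\end{equation}
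For functions of $(u,y/L)$ this follows from (R1), so assume $\tilde f=0$. Square the sum and integrate against a continuous function of $v/L$ with compact support. Pairs with $|u-u'|\le\ve$ contribute $O(\ve)$ by (G1) and (R1). On the other pairs the weight is $(RL)^{-2}$ times a continuous function of the two rescaled positions, so their contribution is infinitesimal.

By invariance of $\mu$ we may replace $P$ by $T_{-v_0}P$, where $v_0$ is uniform in a dyadic cube of $V$ with side about $e^{3l_0}$. For each dyadic subcube $B$ consider the triples $(\ell,m,v)$ such that $v\in B$ has a pencil of size $O(R)$, $\ell$ is incident with $v$, and $m$ is in the pencil. Give them the measure $\pi_B=dv/(R^2|B|)$.

Fix a standard $j$. We color the points, descending the tree of cubes. Each cube inherits the coloring of its parent. Let $\mathsf k_B$ be the conditional expectation of $\mathsf k$ under $\pi_B$, given the colors of $\ell$ and $m$. As long as there are sets of points $S,S'$ with
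$$
\Big|\int(\mathsf k-\mathsf k_B)\,1_S(\ell)\,1_{S'}(m)\,d\pi_B\Big|>1/j ,
$$
we refine the coloring by $S$ and $S'$. Each refinement increases $\int\mathsf k_B^2\,d\pi_B$ by $\gg j^{-2}$. On average this quantity does not decrease when we pass to subcubes. So the expected number of refinements along the cubes containing $v_0$ is $O(j^2)$.

Almost surely, then, there is no refinement within finitely many generations of $l$, for any $j$. Between refinements, the integrals of $\mathsf k$ over pairs of colors are bounded martingales along the tree. So are the mean densities in a pencil of the points with prescribed colors for finitely many $j$, and with $u$ in a prescribed rational interval. The squared increments have bounded sums. Hence for almost every $l$ all these quantities are the same, up to infinitesimals, on all dyadic cubes of size comparable to $L$ at distance $O(L)$ from $v_0$.

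Let the mark consist of $u$ and all the colors. By \eqref{smooth} and the constancy of the densities, its distribution does not depend on $y/L$. For each $j$ we also get one bounded kernel on $\mathsf M\times\mathsf M$ which is valid on all these cubes. Let $\varkappa$ be the integral operator given by a weak limit of these kernels, with the constant factor from \eqref{smooth} included.

Let $\cL X=0$. By \eqref{fred}, $X$ is bounded. Let $\tilde X$ be its conditional expectation given $(\mathsf m,y/L)$, and define $\tilde w$ accordingly. Test the equation against functions $f(\ell)1_B(v)$, use the stopping condition and \eqref{smooth}, and let $j\to\infty$. We find that $w(\ell,v)=(\varkappa\tilde w(\cdot,v))(\mathsf m(\ell))$ almost everywhere, for $v$ in the convex set $\sup_{[-1,1]}|v|<KL$. So $X=\tilde X$. After rescaling $v$ by $L$, the function
$$
\mathsf c(v)=\tilde X_y\big(\cdot,v(u)\big)-v'(u)\,\tilde X_u\big(\cdot,v(u)\big)
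$$
takes its values in the finite-dimensional space $\mathcal E_0=\ker(1-\varkappa)\subset L^\infty(\nu)$.

Let $I_u$ be the ideal of constant coefficient differential operators on $V$ generated by the derivatives along $\{v:v(u)=0\}$. Its complex zero set is the line through $(1,u,u^2)$. For almost every mark, the evaluation of $\mathsf c$ at that mark is annihilated by $I_u^2$. Choose two sets of $\dim\mathcal E_0$ such marks, each separating $\mathcal E_0$, with no value of $u$ in common. The product of the $I_u^2$ over either set annihilates $\mathsf c$, and the two products have only the origin as a common zero. By the Nullstellensatz, $\mathsf c$ is a polynomial of degree bounded in terms of $\dim\mathcal E_0$. Finally $\tilde X_y$ and $-\tilde X_u$ are the values of $\mathsf c$ and of its derivative along $x-u$ at the constant polynomials. So we may take $\mathcal E=\mathcal E_0+u\mathcal E_0$.
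\end{proof}

\subsection{The gain from one rescaling}

Let $\lambda$ be a standard power of $3$ and $K=\lambda^3$. For an integer $|n_1|\le N/2$ put $u_0=n_1/N$ and $v^*=KL(u-u_0)^2$. We compare three pseudometrics:
\begin{itemize}
\item $d^+$ is $d_L$;
\item $d^-$ is $d_L$ applied to $T_{-v^*}P$ and $T_{-v^*}P'$;
\item $d^0$ is the pseudometric $d_L$ of the level $N/\lambda$, applied to $P(\cdot+n_1)$ and $P'(\cdot+n_1)$.
\end{itemize}
For a standard $r_0$ put
$$
\Psi^\pm(P)=\frac1{r_0}\sum_{r=r_0}^{2r_0-1}\log\mu\{P':d^\pm(P,P')\le2^{-r}\}.
$$
Define $\Psi^\pm_{\cC}$ in the same way with the balls intersected with a set $\cC$. Define $\Psi^0$ with the sets $\{d^0\le2^{-r},\ d^+\le\ve_0\}$.

\begin{lemma}\label{gain}
Let $P^*\in\cG$ satisfy the conclusion of Lemma \ref{poly}. The following holds for all sufficiently large $\lambda$, then all sufficiently small $\ve_2$, and then all sufficiently large $r_0$. For every $n_1$ and every internal set $\cC\subset\cG$ of positive measure within $d_L$-distance $\ve_2$ of $P^*$,
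\begin{equation}\label{cell}
\frac1{\mu(\cC)}\int_{\cC}\Big(\Psi^0-\tfrac12\Psi^+_{\cC}-\tfrac12\Psi^-_{\cC}\Big)d\mu\ge\tfrac12\log\lambda .
\end{equation}
\end{lemma}

\begin{proof}
We work on $\cD_{3KL}$, with the operator $\cL$ of $P^*$. By \eqref{fred} it has closed range. By Lemma \ref{poly} the dimension of its kernel $W$ is bounded independently of $K$. For $P\in\cC$ let $x(P)\in W$ be the orthogonal projection of the displacement from $P^*$ to $P$. By \eqref{extend} and \eqref{lin}, the displacement between any $P,P'\in\cC$ equals $x(P')-x(P)$, up to a relative $L^2$ error $O_{K,P^*}(\ve_2)$. We take $\ve_2$ so small that this error is harmless in the comparisons below.

Use $y/KL$ as the vertical coordinate, and put $h=X_u$ and $f=X_y/K$. Then $d^\pm(P,P')$ is comparable, with absolute constants, to the norm $a_\pm$ of $x(P')-x(P)$ from Lemma \ref{boxes}. The box belonging to $d^0$ is the box of that lemma with $r=1/\lambda=K^{-1/3}$, and the distance between partners at the new level is $\lambda|h|+\lambda^2|f|$. Let $|x|_0$ be the sum of
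\begin{itemize}
\item the mean of $\lambda|h|+\lambda^2|f|$ on this box;
\item the mean of $|X_y|=K|f|$ on the smaller box with $r=K^{-1/2}$;
\item a small multiple of $\|x\|_2$, which absorbs the error above.
\end{itemize}
By Lemma \ref{boxes} we have $|x|_0\le C_{P^*}\sqrt{a_+a_-}$, with a constant independent of $K$.

Let $S=\{P'\in\cC:|x(P')-x(P)|_0\le c2^{-r}\}$. For $|y|\le c\lambda2^{-r}$ the translate $S+y/N$ lies in the set $\{d^0\le2^{-r},\,d^+\le\ve_0\}$ around $P$. Translates whose values of $y$ differ by $10c2^{-r}$ are disjoint, because of the second term of $|\cdot|_0$. So this set has measure $\gg\lambda\mu(S)$. Now apply Lemma \ref{convex} to the distribution of $x(P)$ on $\cC$. It shows that the left-hand side of \eqref{cell} is at least $\log\lambda-C_{P^*}$.
\end{proof}

\subsection{Conclusion}

In this last part the constants $C$ do not depend on $\lambda$, $\ve_2$ or $r_0$. We repeatedly use the following consequence of Fubini's theorem. Let $B(P)$ be the balls of a given radius for some pseudometric. Suppose that each of them meets a set $\mathcal A$ in a union of $J$ pieces, and that $B'(P)$ contains every such piece which contains $P$. Then
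\begin{equation}\label{fub}
\int_{\mathcal A}\frac{\mu(B(P))}{\mu(B'(P))}\,d\mu(P)\le J .
\end{equation}
In particular the logarithms of such ratios are uniformly integrable when $J$ is finite.\\

Let $n^*$ be a uniform integer in $[0,N_0)$, and let $n_N$ be the multiple of $N$ nearest to $n^*$. Put $P_N=P(\cdot+n_N)$, and let $\Psi_N=\Psi^+(P_N)\le0$, computed at the level $N$. We first show that $\Psi_N$ cannot fall quickly as $N$ decreases. More precisely, for active $N$ there are events $\cG_N$ of probability $\approx1$ and random variables $Z_N\ge0$ with $\E Z_N\le C$ such that
\begin{align}
\Psi_N&\ge-Cl_0-Z_N&&\text{on }\cG_N,\label{low}\\
\Psi_{N/\tau}&\ge\Psi_N-C\log\tau-Z_N-Z_{N/\tau}&&\text{on }\cG_N\cap\cG_{N/\tau},\label{cross}
\end{align}
for all powers $\tau$ of $3$. For inactive $N$ we let $\cG_N$ be empty.

Write $B_L(\ve)$ for the $d_L$-ball about $P_N$. By Lemma \ref{cover} and \eqref{fub}, for each standard $\ve\le\ve_0$ the three quantities
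$$
\frac{e^{-Cl_0}}{\mu(B_L(\ve))},\qquad\frac{\mu(B_L(\ve))}{\mu(\cG\cap B_L(c\ve))},\qquad\sum_{\tau\le\sqrt L}\tau^{-C}\frac{\mu(B_{L/\tau}(\ve))}{\mu(B_L(\ve))}
$$
have bounded integrals over $\cG$. On $\cG$ let $Z_N$ be the average over $\ve=2^{-r}$ of the logarithm of one plus their sum, and let $Z_N=0$ elsewhere. This gives \eqref{low}, which implies \eqref{cross} when $\tau>\sqrt L$.

Let $\tau\le\sqrt L$. The box of scale $L/\tau$ at the level $N/\tau$ is a vertical strip of $\cD_L$ of width $2/\tau$, and its distance function is at most $\rho_L$. For $P'\in\cG\cap B_L(c\ve)$, all but a negligible part of the points in $\cD_L$ have partners within $Cc\ve$. By the Hardy--Littlewood maximal inequality, for almost every $n^*$ the exceptions are negligible in all these strips at once. Let $\cG_N$ be the event that $P_N\in\cG$ and that this holds for at least half of these $P'$, for each $\ve=2^{-r}$. It has probability $\approx1$ by Fubini's theorem. On $\cG_N\cap\cG_{N/\tau}$ such $P'$ belong to the ball of radius $\ve$ at the level $N/\tau$ and scale $L/\tau$. The second and third quantities above now give \eqref{cross}.\\

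Fix a small standard $\theta>0$. The conclusion of Lemma \ref{gain} is an internal property of $P^*$ once the parameters are given. By continuity of Loeb measure we can choose an arbitrarily large $\lambda$, and then $\ve_2$ and $r_0$, so that it holds with probability at least $1-\theta$ over $(N,l,p,P^*)$. We also require $K^C2^{-r_0}\le\ve_2$.

For each $(N,l,p)$ take a maximal $\ve_2$-separated set of such $P^*$. Partition the elements of $\cG$ within distance $\ve_2$ of this set into cells $\cC$, one for each center. Let $\mathcal A$ be the union of the cells and $\theta_N=1-\mu(\mathcal A)$. By \eqref{extend} and Lemma \ref{cover}(a), a $d^\pm$-ball of radius $2^{-r}$ meets boundedly many cells. So \eqref{fub} gives
$$
\int_{\mathcal A}\big(\Psi^\pm-\Psi^\pm_{\cC}\big)\,d\mu\le C .
$$

The involution $\iota:P\mapsto T_{v^*}(-P)$ preserves $\mu$ and interchanges $d^+$ and $d^-$. Hence $\Psi^--\Psi^+$ has integral zero over $\cG\cup\iota\cG$. By \eqref{extend}, Lemma \ref{cover}(a) and \eqref{fub}, the integral of $\exp|\Psi^--\Psi^+|$ over this set is at most $K^C$. By Jensen's inequality the integral of $\Psi^--\Psi^+$ over $\mathcal A$ is at least $-C\theta_N\log\lambda-C$. Together with \eqref{cell} we obtain
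$$
\int_{\mathcal A}(\Psi^0-\Psi^+)\,d\mu\ge\big(\tfrac12-C\theta_N\big)\log\lambda-C .
$$

Take $n_1=n_{N/\lambda}-n_N$, so that $\Psi_{N/\lambda}\ge\Psi^0(P_N)$. Let $\mathcal A_N$ be the event $\{P_N\in\mathcal A\}\cap\cG_N\cap\cG_{N/\lambda}$. The positive part of $\Psi^0-\Psi^+$ is uniformly integrable on $\cG$, by \eqref{fub}. So whenever both levels are active,
\begin{equation}\label{step}
\E\big[(\Psi_{N/\lambda}-\Psi_N)1_{\mathcal A_N}\big]\ge\big(\tfrac12-C\theta_N\big)\log\lambda-C .
\end{equation}

Let $N$ run through a maximal geometric progression of levels with ratio $\lambda$. It has $J\asymp\log N_0/\log\lambda$ terms. We can choose the progression, $l$ and $p$ so that $\theta_N$ is at most $2\theta$ on average. Apply \eqref{cross} between consecutive steps at which $\mathcal A_N$ occurs, \eqref{low} at the first of them, and $\Psi\le0$ at the last. This gives, pointwise,
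$$
\sum_N(\Psi_{N/\lambda}-\Psi_N)1_{\mathcal A_N}\le Cl_0+C\log\lambda\sum_N(1-1_{\mathcal A_N})+3\sum_NZ_N .
$$
We take expectations, divide by $J$, and use \eqref{step} and $l_0/J\approx0$. The result is
$$
\big(\tfrac12-C\theta\big)\log\lambda\le C .
$$
This is false if $\theta$ was chosen small and then $\lambda$ large, which proves the theorem.

\end{document}
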